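# Unimodular triangulations of cones by vectors whose length depends only on the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every pointed rational $d$-cone $C$ has a unimodular triangulation whose generators lie in $c_d\Delta_C$, where $\Delta_C$ is the convex hull of the origin and the extreme integral generators, and $c_d\le 2^{d^{O(d)}}$ depends only on $d$. Earlier bounds grow with the multiplicity of the cone. The same construction gives a uniform Knudsen–Mumford–Waterman theorem: in each dimension, one dilation factor gives every lattice polytope a unimodular triangulation.

## 1. Introduction

Let $C\subset\mathbb R^d$ be a pointed rational cone of dimension $d$. Let $\Delta_C$ be the convex hull of $0$ and the primitive generators of its extreme rays. If $C$ is simplicial, its multiplicity is $\mu=d!\operatorname{vol}\Delta_C$. A *unimodular triangulation* of $C$ is a fan with support $C$ in which each maximal cone $D$ is generated by a basis $\operatorname{Hilb}(D)$ of $\mathbb Z^d$. One seeks such a triangulation with all $\operatorname{Hilb}(D)\subset c\Delta_C$ and $c$ small.

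### Previous results

For simplicial cones of arbitrary dimension, the known bounds are as follows.

* Bruns and Gubeladze [BG, Theorem 4.1] gave a bound exponential in $\mu$.
* Bruns and von Thaden [BvT] obtained $c=\frac{d^2}{64}\,\mu^{\varrho\log_2\mu+\varepsilon}$ for $\mu>1$, with $\varrho\approx0.29$ and $\varepsilon\approx5.88$.
* Von Thaden [vT] obtained $c=\frac d4\,\mu^{\gamma d+2\log_2d+\kappa}$ for $\mu>1$, with $\gamma\approx0.53$ and $\kappa\approx0.88$. To my knowledge this is the best previous dependence on $\mu$.

A bound independent of $\mu$ in all dimensions was known for unimodular *covers*, where the cones may overlap [BG].

For a lattice polytope $P$, Knudsen, Mumford and Waterman [KKMS] proved that some dilate $\nu P$ has a unimodular triangulation. Haase, Paffenholz, Piechnik and Santos [HPPS] bounded $\nu$ in terms of the dimension and volume of $P$. Liu [L] showed that every $\nu$ beyond a threshold depending on $P$ works. In dimension three, $\nu=4$ works for all $P$ [KS], as does every $\nu\ge6$ [SZ]. Whether a factor depending only on the dimension exists in general is posed as an open problem in [HPPS] and [L].

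### New results

We remove the dependence on the multiplicity, and we do not need $C$ to be simplicial.

**Theorem A.** *For every $d\ge2$ there is a constant $c_d\le2^{d^{O(d)}}$ such that every pointed rational $d$-cone $C\subset\mathbb R^d$ has a unimodular triangulation $C=D_1\cup\dots\cup D_t$ with $\operatorname{Hilb}(D_i)\subset c_d\Delta_C$ for all $i$.*

**Theorem B.** *For every $n\ge2$ there is a positive integer $\nu_n$ such that $\nu_nP$ has a unimodular triangulation for every lattice $n$-polytope $P\subset\mathbb R^n$.*

The *denominator* of $x\in\mathbb Q^n$ is the least positive integer $q$ with $qx\in\mathbb Z^n$. The *width* of a linear form $u$ on a polytope $X$ is $\max_Xu-\min_Xu$. Both theorems are deduced from the following one.

**Theorem C.** *For every $n\ge2$ there is an integer $M_n\le2^{n^{O(n)}}$ such that every lattice polytope in $\mathbb R^n$ has a rational triangulation with these properties:*

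1. *Every vertex has denominator at most $M_n$.*
2. *On every simplex, some $n$ linearly independent integral linear forms have width at most $M_n$.*

*In particular, every simplex has Euclidean volume at most $M_n^n$.*

### Method and credits

For a simplex, consider the common kernel $W$ of the integral forms that have small width on it. We lower the maximum of $\dim W$ by one in each of $n$ rounds. A round reduces to the case of a join of simplices whose directions span $W$. We cut such a join into pieces arranged like a pinwheel. Each piece can be subdivided, without subdividing its boundary, so that the flatness theorem supplies a new form of small width on every cell.

The pinwheel was suggested by the two monotone paths in a cross-section of an empty tetrahedron used in [KS, SZ]. Its sign rule is a folklore hat-guessing strategy. Reducing to joins by subdividing the base of a projection is familiar from semistable reduction [AK, ALT]. The lifting in Lemma 4 is a form of the Cayley trick [HRS]. Section 5 uses the reduction to powers of two from [BvT].

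Apart from elementary polyhedral geometry, Theorems A and C use only the following result.

**Flatness theorem** (Khinchine; the bound is from [KL]). *There is $\Phi_n=O(n^2)$ with the following property. Let $L$ be an affine lattice of rank between $1$ and $n$. Let $X$ be a full-dimensional polytope in $\operatorname{aff}L$ with no point of $L$ in its interior. Then some nonzero linear form on the span of $L-L$, integral on $L-L$, has width at most $\Phi_n$ on $X$.*

## 2. Conventions and gluing

A *complex* $S$ is a finite face-to-face complex of rational polytopes, with support $|S|$. Every complex can be triangulated without new vertices, by pulling its vertices in a fixed order. Interiors and boundaries of polytopes are relative. We write $\operatorname{dir}X$ for the linear space parallel to $\operatorname{aff}X$. If $X$ and $Y$ lie in disjoint faces of a simplex, we write $X*Y=\operatorname{conv}(X\cup Y)$.

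**Bounded quantities.** In Sections 2–4 we fix integers $n,M\ge2$. A quantity is *bounded* if its absolute value is at most $M^{q(n)}$, where $q$ is a polynomial independent of all data. When a statement has bounded quantities in its hypotheses, the polynomial in its conclusion depends only on the polynomials in its hypotheses. A reader interested only in the existence of the constants may read "bounded" as "bounded in terms of $n$ and $M$".

A polytope or complex has *bounded denominators* if each of its vertices has bounded denominator. We require neither a common denominator nor a bound on the number of cells. Products of $O(n)$ bounded numbers are bounded, and so are determinants of size $O(n)$ with bounded entries. Cramer's rule therefore gives:

> **(2.1)** A polytope in $\mathbb R^l$, $l\le n+1$, has vertices with bounded coordinates and bounded denominators if and only if it can be defined by equations and inequalities with bounded integer coefficients.

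**Plain polytopes.** A polytope $X$ in a simplex $\sigma$ is *plain in $\sigma$* if the barycentric coordinate vectors of its vertices have bounded denominators. In a simplicial complex, this does not depend on which simplex containing $X$ is used. If $X$ is plain in $\sigma$ and $\sigma$ is plain in $\tau$, then $X$ is plain in $\tau$.

If $\sigma$ has bounded denominators, so does every plain polytope in it. The converse fails, because barycentric coordinates of lattice points can have denominators as large as the normalized volume of $\sigma$.

The next lemma shows that subdivisions which disagree only along plain cells can be reconciled.

**Lemma 1.** *Let $T$ be a simplicial complex in $\mathbb R^n$ with bounded denominators. Let $(S_a)$ be a finite family of complexes with bounded denominators such that $\bigcup_a|S_a|=|T|$ and every cell lies in a simplex of $T$. Suppose $S_a^0\subset S_a$ are subcomplexes of plain cells with*
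$$|S_a|\cap|S_b|\subset|S_a^0|\qquad\text{for all }a\ne b.$$
*Then $|T|$ has a triangulation $T'$ with bounded denominators such that every cell of every $S_a$ is a union of simplices of $T'$, and every simplex of $T'$ in $\bigcup_a|S_a^0|$ is plain.*

*Proof.* By (2.1), there is a bounded $B$ such that every cell of every $S_a^0$ is defined, in a simplex of $T$, by homogeneous equations and inequalities in the barycentric coordinates with integer coefficients in $[-B,B]$. Cut every simplex of $T$ by all hyperplanes with such coefficients. These subdivisions agree on common faces. Triangulate the resulting complex without new vertices, obtaining $A$. The simplices of $A$ are plain by (2.1). Each cell of each $S_a^0$ is a union of simplices of $A$, and we use these simplices to triangulate it.

Treat the cells $X\in S_a\setminus S_a^0$ in order of increasing dimension. Cone the already triangulated boundary of $X$ from the barycenter of $\dim X+1$ affinely independent vertices of $X$. This point is interior to $X$ and has bounded denominator.

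The interior of such an $X$ meets no $|S_b|$ with $b\ne a$. Hence the interiors of all the simplices constructed partition $|T|$. The family is also closed under taking faces, so it is a triangulation. ∎

**Thin polytopes.** Let $W\ne0$ be a rational subspace of $\mathbb R^n$. A *$W$-form* is a real linear form on $\mathbb R^n$ that is integral on $W\cap\mathbb Z^n$ and does not vanish identically on $W$. A polytope is *$W$-thin* if some $W$-form has bounded width on it. Thinness passes to subpolytopes. It also passes to joins:

> **(2.2)** If $\gamma*\rho$ is a simplex, $W\subset\operatorname{dir}\gamma$, and $\emptyset\ne X\subset\gamma$ is $W$-thin, then $X*\rho$ is $W$-thin.

Indeed, let $u$ be a $W$-form of bounded width on $X$, and let $x_0\in X$. Take an affine function equal to $u$ on $\gamma$ and to $u(x_0)$ on $\rho$. Its linear part is a $W$-form whose width on $X*\rho$ equals that of $u$ on $X$.

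If $\sigma$ is a simplex with $W\subset\operatorname{dir}\sigma$, then $\sigma$ has a unique smallest face whose direction space contains $W$. It is spanned by the vertices whose barycentric coordinates vary along $W$. We call it the *$W$-support* of $\sigma$.

**Definition.** Let $\gamma$ be a simplex with $W\subset\operatorname{dir}\gamma$. A *$W$-subdivision* of $\gamma$ is a subdivision with bounded denominators in which all cells are $W$-thin and all cells contained in $\partial\gamma$ are plain in $\gamma$.

**Lemma 2.** *Let $T$ be a simplicial complex with bounded denominators. Let $\Gamma\subset T$ be such that no simplex of $T$ has two different faces in $\Gamma$. Suppose every $\gamma\in\Gamma$ has a $W_\gamma$-subdivision. Then $T$ has a simplicial refinement $T'$ with bounded denominators such that, whenever $\sigma'\in T'$ lies in $\sigma\in T$:*

* *if $\sigma$ has a face $\gamma\in\Gamma$, then $\sigma'$ is $W_\gamma$-thin;*
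* *otherwise $\sigma'$ is plain in $\sigma$.*

*Proof.* For $\gamma\in\Gamma$, let $S_\gamma$ consist of the joins $X*\rho$, where $X$ is a cell of the given subdivision of $\gamma$ and $\rho$ is in the link of $\gamma$. Either may be empty. Let $S_\gamma^0$ consist of the joins with $X\subset\partial\gamma$; these are plain. Let $S_*=S_*^0$ consist of the simplices of $T$ with no face in $\Gamma$.

The set $|S_\gamma|\setminus|S_\gamma^0|$ is the open star of $\gamma$. By hypothesis it meets neither $|S_*|$ nor any other $|S_{\gamma'}|$. Apply Lemma 1 and (2.2). ∎

## 3. Subdividing a join

This section contains the main construction.

**Proposition 3.** *Let $\gamma=Q_1*\dots*Q_k\subset\mathbb R^n$ be a simplex with bounded denominators, where $k\ge1$ and each face $Q_i$ has positive dimension. Put $W=\bigoplus_i\operatorname{dir}Q_i$. Then $\gamma$ has a $W$-subdivision.*

### 3.1. Pieces

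The Minkowski sum $Q=Q_1+\dots+Q_k$ is a product of simplices with $\operatorname{dir}Q=W$. Its nonempty faces are the sums $F=F_1+\dots+F_k$ of nonempty faces $F_i$ of $Q_i$.

Let $\lambda_i$ be the sum of the barycentric coordinates on $\gamma$ belonging to the vertices of $Q_i$. Then $\lambda=(\lambda_1,\dots,\lambda_k)$ maps $\gamma$ onto $\operatorname{conv}(e_1,\dots,e_k)$, with fibers $\sum_i\lambda_iQ_i$. The fiber over the barycenter $b$ is $\frac1kQ$. The simplices
$$\beta_J=\operatorname{conv}(\{b\}\cup\{e_i:i\in J\}),\qquad J\subsetneq\{1,\dots,k\},$$
and their faces triangulate $\operatorname{conv}(e_1,\dots,e_k)$.

For a polytope $R\subset Q$ and a nonempty face $F$ of $Q$, define
$$K_J(R,F)=\operatorname{conv}\Big(\tfrac1kR\cup\bigcup_{i\in J}F_i\Big).$$
This polytope maps onto $\beta_J$. Its fiber over $\lambda\in\beta_J$ is
$$mR+\sum_{i=1}^k(\lambda_i-m)F_i,\qquad\text{where }m=\min_i\lambda_i.\tag{3.1}$$
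Hence $K_J\cap K_{J'}=K_{J\cap J'}$, which is a face of both. So the $K_J(R,F)$ and their faces form a complex $\mathcal K(R,F)$.

When $\dim R=\dim W$, we call $\mathcal K(R,F)$ a *piece*. Its support need not be convex. The $K_J$ are its *inner* cells, and all other cells are *outer*. We use three facts.

**(a)** The outer cells are exactly the cells disjoint from $\frac1k\operatorname{int}R$, so they form a subcomplex. Indeed, a linear form maximized on $K_J$ at a point of $\frac1k\operatorname{int}R$ vanishes on $W$. The face it defines is therefore some $K_{J'}$.

**(b)** A point of the piece lying in no outer cell is interior to some $K_J$. So it has $m>0$ and is interior to the fiber (3.1), which has dimension $\dim W$.

**(c)** The sets $\frac1kQ$ and $Q_i$ ($i\in J$) lie in affinely independent cosets of $W$. So any linear form on $W$ is induced by an affine function on $\mathbb R^n$ with arbitrarily prescribed values at one point of each of these cosets.

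Let $D$ be a bounded common denominator of the vertices of $\gamma$, and put
$$\Lambda=\frac1{2n^2D}\mathbb Z^n,\qquad\eta=\frac1{2n}.$$
The lattice $\Lambda$ stays fixed throughout the following induction.

**Lemma 4.** *Let $\mathcal K(R,F)$ be a piece with $F\ne Q$. Suppose $R=N+r\eta F$, where $N$ is a polytope with vertices in $\Lambda$ and $r>\dim F$ is an integer. Then $\mathcal K(R,F)$ has a refinement such that:*

* *all vertices lie in $\frac1k\Lambda$;*
* *no outer cell is subdivided;*
* *on every cell, some $W$-form has width at most $\Phi_n$.*

*Proof.* We use induction on $p=\dim F$. Note that $p<\dim W\le n$. Put $E=\operatorname{dir}F$ and $N'=N+\eta F$. Then $\operatorname{dir}N'=W$ and $R=N'+(r-1)\eta F$.

A bar denotes projection modulo $E$. The image $L$ of $\Lambda\cap\operatorname{aff}N'$ is an affine lattice of rank $\dim W-p\ge1$. Let $Y=L\cap\operatorname{int}\overline{N'}$.

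*Step 1: every $y\in Y$ has a preimage $x_y\in\Lambda\cap\operatorname{int}N'$.*

Choose affinely independent vertices $v_0,\dots,v_p$ of $F$. The vectors $a_j=(v_j-v_0)/(2n^2)$, $1\le j\le p$, lie in $\Lambda$ and form a basis of $E$. The fiber of $N'$ over $y$ contains a translate of $\eta F$, and hence a simplex $x_0+\operatorname{conv}(0,na_1,\dots,na_p)$.

Adding integer multiples of the $a_j$ to a preimage of $y$ in $\Lambda$, we obtain
$$x_y=x_0+\sum_jc_ja_j\in\Lambda,\qquad0<c_j\le1.$$
Since $\sum_jc_j\le p<n$, this point is interior to the fiber. Since $y$ is interior to $\overline{N'}$, the point $x_y$ is interior to $N'$.

*Step 2: a subdivision into smaller pieces.*

Choose a positive, strictly concave function $g$ on $\overline{N'}$. In $\mathbb R^n\times\mathbb R$, with coordinates $(x,z)$, put
$$\begin{aligned}
\widehat N&=\operatorname{conv}\big((N'\times\{0\})\cup\{(x_y,g(y)):y\in Y\}\big),\\
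\widehat R&=\widehat N+\big((r-1)\eta F\times\{0\}\big),\\
\widehat K_J&=\operatorname{conv}\Big(\tfrac1k\widehat R\cup\bigcup_{i\in J}(F_i\times\{0\})\Big).
\end{aligned}$$
The upper faces of $\widehat K_J$ project to a subdivision of $K_J$. For $J'\subset J$, the part of $\widehat K_J$ above $K_{J'}$ is $\widehat K_{J'}$. So these subdivisions fit together into a refinement $\mathcal K'$ of the piece. Every vertex of $\widehat K_J$ of nonzero height lies above $\frac1k\operatorname{int}R$. By (a), no outer cell is subdivided.

Let $\xi$ be a linear form on $W$, extended arbitrarily to $\mathbb R^n$. Let $F^\xi=\sum_iF_i^\xi$ be the face of $F$ maximizing $\xi$. Let $N_\xi$ be the projection to $\mathbb R^n$ of the face of $\widehat N$ maximizing $\xi(x)+z$. Its vertices lie in $\Lambda$. The upper faces of $\widehat R$ project to the polytopes
$$R_\xi=N_\xi+(r-1)\eta F^\xi .$$
Let $\Xi$ be the finite set of $\xi\in W^*$ with $\dim R_\xi=\dim W$. It indexes the maximal cells of this subdivision of $R$.

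We claim that the maximal cells of $\mathcal K'$ in $K_J$ are exactly the $K_J(R_\xi,F^\xi)$ with $\xi\in\Xi$. Consider the face of $\widehat K_J$ maximizing $\psi(x)+z$, where $\psi$ is linear, and let $\xi=\psi|_W$. Its projection is the convex hull of some of the sets $\frac1kR_\xi$ and $F_i^\xi$ ($i\in J$). For it to have full dimension, all these sets must occur, since its image must have dimension $\dim\beta_J$.

If they all occur, its dimension is $|J|+\dim R_\xi$. Here we use $\operatorname{dir}F^\xi\subset\operatorname{dir}R_\xi$, which holds because $r>1$ or $p=0$. Conversely, by (c), every $\xi$ has an extension $\psi$ for which all the sets occur. This proves the claim, and so
$$\mathcal K'=\bigcup_{\xi\in\Xi}\mathcal K(R_\xi,F^\xi).\tag{3.2}$$

The piece indexed by $\xi$ meets $\frac1kQ$ in $\frac1kR_\xi$. By (a), a cell shared by two of these pieces is outer in both. Likewise, an outer cell of $\mathcal K(R,F)$ is outer in every new piece containing it. We may therefore refine the pieces in (3.2) independently, provided we leave their outer cells intact.

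*Step 3: pieces with $F^\xi\ne F$.*

Here $\dim F^\xi<p\le r-1$, so the induction hypothesis applies to $R_\xi=N_\xi+(r-1)\eta F^\xi$. This case does not occur when $p=0$.

*Step 4: pieces with $F^\xi=F$ need no further subdivision.*

Here $\xi$ vanishes on $E$, and $\overline{N_\xi}$ is full-dimensional in $\operatorname{aff}L$. So there is an affine function $\alpha$ on $\operatorname{aff}L$ such that $z\le\alpha(\bar x)$ on $\widehat N$, with equality on the upper face above $N_\xi$. In particular,
$$g(y)\le\alpha(y)\qquad\text{for all }y\in Y.$$
On the other hand, positivity and concavity of $g$ give $z\le g(\bar x)$ on $\widehat N$. Hence $g\ge\alpha$ on $\overline{N_\xi}$. Strict concavity then gives $g>\alpha$ on its interior. Thus $\overline{N_\xi}$ has no point of $L$ in its interior.

By the flatness theorem, there is a nonzero form $u$ on $W$ that vanishes on $E$, is integral on $W\cap\Lambda\supset W\cap\mathbb Z^n$, and has width at most $\Phi_n$ on $N_\xi$. It has the same width on $R_\xi$, and it has width zero on every $F_i$.

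For each $J$, use (c) to extend $u$ to an affine function that vanishes at a point of $\frac1kR_\xi$ and on all $F_i$ with $i\in J$. Its linear part is a $W$-form of width at most $\Phi_n$ on $K_J(R_\xi,F)$, and hence on all faces of that cell. ∎

### 3.2. The pinwheel

The simplex $\gamma$ is the support of $\mathcal K(Q,Q)$, to which Lemma 4 does not apply. We now cut it into $2^k$ pieces to which the lemma does apply.

For each $i$, let $Q_i^+$ be a vertex of $Q_i$ and let $Q_i^-$ be the opposite facet. For $s\in\{+,-\}^k$, set $s_{k+1}=-s_1$ and define
$$R_s=\sum_{i=1}^k\Big(\tfrac12Q_i+\tfrac12Q_i^{s_i}\Big),\qquad
F_{s,i}=\begin{cases}Q_i&\text{if }s_i=s_{i+1},\\Q_i^{s_i}&\text{if }s_i\ne s_{i+1},\end{cases}\qquad
F_s=\sum_{i=1}^kF_{s,i}.$$
Let $\mathcal K_s=\mathcal K(R_s,F_s)$. When $Q$ is a square, the $R_s$ are its four quarters, and each is assigned an adjacent side $F_s$ in rotational order.

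**Lemma 5.** *The sets $|\mathcal K_s|$ cover $\gamma$. A point of $|\mathcal K_s|$ that lies in $\partial\gamma$, or in $|\mathcal K_{s'}|$ for some $s'\ne s$, belongs to an outer cell of $\mathcal K_s$.*

*Proof.* Fix $\lambda$ with $m=\min_i\lambda_i>0$. The fiber of $\gamma$ over $\lambda$ is the product of the simplices $\lambda_iQ_i$. Let $z_i\in[0,\lambda_i]$ be the barycentric coordinate on $\gamma$ of the vertex $Q_i^+$. Put
$$I_i^-=[0,\tfrac m2],\qquad I_i^0=[\tfrac m2,\lambda_i-\tfrac m2],\qquad I_i^+=[\lambda_i-\tfrac m2,\lambda_i].$$
For $a,a'\ge0$ with $a+a'=\lambda_i$, we have, inside $\lambda_iQ_i$,
$$aQ_i+a'Q_i^+=\{z_i\ge a'\},\qquad aQ_i+a'Q_i^-=\{z_i\le a\}.$$
By (3.1), the fiber of $|\mathcal K_s|$ is therefore given by the conditions
$$z_i\in I_i^{s_i}\cup I_i^0\quad\text{if }s_i=s_{i+1},\qquad\qquad z_i\in I_i^{s_i}\quad\text{if }s_i\ne s_{i+1}.$$

Consider a point of the fiber of $\gamma$ for which no $z_i$ is an endpoint of $I_i^0$. Define $\theta\in\{-,0,+\}^k$ by $z_i\in I_i^{\theta_i}$. Then $\theta\ne0$, because $I_i^0$ is a single point when $\lambda_i=m$. The point lies in $|\mathcal K_s|$ exactly when
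$$s_i=\theta_i\ \text{ whenever }\theta_i\ne0,\qquad s_i=s_{i+1}\ \text{ whenever }\theta_i=0.$$
This system has exactly one solution $s$: start at an index with $\theta_i\ne0$ and determine the other signs in reverse cyclic order.

So the fibers of the pieces over $\lambda$ are full-dimensional polytopes that cover the fiber of $\gamma$ and have disjoint interiors. Points with $m>0$ are dense in $\gamma$, so the pieces cover $\gamma$.

By (b), a point of $|\mathcal K_s|$ in no outer cell has $m>0$ and is interior to its fiber in $|\mathcal K_s|$. It therefore lies in the interior of $\gamma$ and in no other piece. ∎

*Proof of Proposition 3.* Since $s_{k+1}=-s_1$, some $i$ has $s_i\ne s_{i+1}$. Hence $F_s\ne Q$.

Each $\frac12F_{s,i}$ is one of the two summands in the $i$-th term of $R_s$. So
$$R_s=N_s+\tfrac12F_s=N_s+n\eta F_s,$$
where $N_s$ has vertices in $\frac1{2D}\mathbb Z^n\subset\Lambda$. Lemma 4 applies with $r=n$. It gives a refinement $S_s$ of $\mathcal K_s$ with bounded denominators and $W$-thin cells.

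Let $S_s^0\subset S_s$ be the subcomplex of outer cells of $\mathcal K_s$. These cells are plain in $\gamma$, since their vertices have barycentric coordinates in $\frac1{2k}\mathbb Z$. By Lemma 5 we may apply Lemma 1, with $T$ the complex of faces of $\gamma$. Lemma 5 also gives $\partial\gamma\subset\bigcup_s|S_s^0|$. The resulting triangulation is therefore a $W$-subdivision. ∎

## 4. Proof of Theorem C

We first pass from joins to general simplices.

**Lemma 6.** *Let $\tau\subset\mathbb R^n$ be a simplex with bounded denominators. Let $u_1,\dots,u_l$, where $0\le l<n$, be integral forms of bounded width on $\tau$, with common kernel $W$. Suppose that $W\subset\operatorname{dir}\tau$ and that $\tau$ is its own $W$-support. Then $\tau$ has a $W$-subdivision.*

*Proof.* Let $v_0$ be a vertex of $\tau$, and let $D$ be a bounded common denominator of its vertices. The affine map
$$\pi(x)=D\cdot\big(u_1(x-v_0),\dots,u_l(x-v_0)\big)$$
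sends the vertices of $\tau$ to integer points with bounded coordinates.

For every face $\phi$ of $\tau$, describe $\pi(\phi)$ as in (2.1). Cut $\pi(\tau)$ by all hyperplanes occurring in these descriptions, and triangulate without new vertices. In the resulting triangulation $\mathcal B$, every $\pi(\phi)$ is the support of a subcomplex. By (2.1), the simplices of $\mathcal B$ have descriptions with bounded integer coefficients. Hence the polytopes $\phi\cap\pi^{-1}(\beta)$, for faces $\phi$ of $\tau$ and $\beta\in\mathcal B$, form a subdivision of $\tau$ into plain cells.

Every vertex $x$ of this subdivision maps to a vertex of $\mathcal B$. To see this, choose $\phi$ and $\beta$ with $x\in\operatorname{int}\phi$ and $\pi(x)\in\operatorname{int}\beta$. Then $\beta\subset\pi(\phi)$. If $\dim\beta>0$, lift a nonzero vector of $\operatorname{dir}\beta$ to $e\in\operatorname{dir}\phi$. For small $\epsilon>0$, both points $x\pm\epsilon e$ lie in $\phi\cap\pi^{-1}(\beta)$, so $x$ is not a vertex.

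Triangulate the subdivision without new vertices, obtaining $T$. Let $\sigma\in T$ be maximal, and group its vertices by their images under $\pi$. These images are vertices of one simplex of $\mathcal B$, so the distinct images are affinely independent. Consequently, a vector $\sum_vc_vv\in\operatorname{dir}\sigma$, with $\sum_vc_v=0$, lies in $W$ exactly when its coefficients sum to zero in every group.

Let $Q_1,\dots,Q_k$ be the faces spanned by the groups with at least two vertices. Then $W=\bigoplus_i\operatorname{dir}Q_i$, and the $W$-support of $\sigma$ is $Q_1*\dots*Q_k$. By Proposition 3, this support has a $W$-subdivision.

Let $\Gamma$ be the set of these supports. Each is minimal among the simplices of $T$ whose direction space contains $W$. So no simplex has two faces in $\Gamma$. No simplex in $\partial\tau$ has a face in $\Gamma$, because $\tau$ is its own $W$-support.

Lemma 2 now gives a refinement with bounded denominators in which all cells are $W$-thin. Its boundary cells are plain in simplices of $T$, and hence plain in $\tau$. ∎

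For a rational polytope $X$, let $W_M(X)$ be the common kernel of all integral forms on $\mathbb R^n$ of width at most $M$ on $X$. Then $W_M(X)\subset\operatorname{dir}X$, and
$$W_{M'}(X')\subset W_M(X)\qquad\text{whenever }X'\subset X\text{ and }M'\ge M.\tag{4.1}$$

**Proposition 7.** *There is a polynomial $q$ with positive integer coefficients and the following property. Let $f\ge1$. Let $T$ be a simplicial complex in $\mathbb R^n$ whose vertices have denominators at most $M$, with $\dim W_M(\sigma)\le f$ for all $\sigma\in T$. Put $M'=M^{q(n)}$. Then $T$ has a simplicial refinement $T'$ whose vertices have denominators at most $M'$, with $\dim W_{M'}(\sigma')\le f-1$ for all $\sigma'\in T'$.*

*Proof.* Let $\Gamma$ consist of those $\tau\in T$ for which $\dim W_M(\tau)=f$ and $\tau$ is its own $W_M(\tau)$-support. By Lemma 6, each such $\tau$ has a $W_M(\tau)$-subdivision.

If $\tau\in\Gamma$ is a face of $\sigma$, then (4.1) and the dimension bound give $W_M(\tau)=W_M(\sigma)$. So $\tau$ is the $W_M(\sigma)$-support of $\sigma$, and it is the only face of $\sigma$ in $\Gamma$. Lemma 2 gives a refinement $T'$ with bounded denominators.

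Let $\sigma'\in T'$ lie in $\sigma\in T$, and put $W=W_M(\sigma)$. If $\dim W<f$, then (4.1) suffices. Assume $\dim W=f$, and let $\tau$ be the $W$-support of $\sigma$. We claim that $\sigma'$ is $W$-thin.

* If $W_M(\tau)=W$, then $\tau\in\Gamma$, and the claim follows from Lemma 2.
* Otherwise $W_M(\tau)\subsetneq W$. Then some integral form of width at most $M$ on $\tau$ does not vanish on $W$. So $\tau$ is $W$-thin, and by (2.2) so are $\sigma$ and $\sigma'$.

Let $u$ be a $W$-form of bounded width on $\sigma'$. It remains to make $u$ integral. Since $W\cap\mathbb Z^n$ is a direct summand of $\mathbb Z^n$, some integral form $u_0$ agrees with $u$ on $W$. The annihilator of $W$ has a basis of integral forms $u_1,\dots,u_{n-f}$, each of width at most $M$ on $\sigma$. Write $u=u_0+\sum_{j\ge1}c_ju_j$ with $c_j\in\mathbb R$, and put
$$u'=u_0+\sum_{j\ge1}\lfloor c_j\rfloor u_j .$$
The form $u'$ is integral and does not vanish on $W$. Its width on $\sigma'$ exceeds that of $u$ by at most $nM$. For a sufficiently large polynomial $q$, we therefore have $W_{M'}(\sigma')\subset W\cap\ker u'$, which has dimension $f-1$. ∎

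*Proof of Theorem C.* Start with any lattice triangulation of the polytope and with $M=2$. Apply Proposition 7 for $f=n,n-1,\dots,1$. This gives properties 1 and 2 with
$$M_n=2^{q(n)^n}=2^{n^{O(n)}}.$$
The forms in property 2 define a linear map with determinant at least $1$ in absolute value. It sends the simplex into a cube of side $M_n$, which proves the volume bound. ∎

## 5. Proof of Theorem A

Apply Theorem C to $\Delta_C\subset\mathbb R^d$, and write $M=M_d$. The origin is a vertex of the triangulation. The cones spanned by the simplices containing it form a simplicial fan with support $C$.

On each ray, mark the lattice vector obtained by multiplying the corresponding vertex by its denominator. For $x\in C$, let $h(x)=\min\{t\ge0:x\in t\Delta_C\}$. This function is subadditive and positively homogeneous. For a maximal cone $\sigma$ with marked vectors $w_1,\dots,w_d$, put
$$\delta(\sigma)=|\det(w_1,\dots,w_d)|,\qquad H(\sigma)=\sum_ih(w_i).$$
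Theorem C gives
$$H(\sigma)\le dM,\qquad\delta(\sigma)\le V:=d!\,M^{2d}.$$
Put $\ell=\log_2V$. We finish with a crude version of the method of [BvT], applied to the whole fan.

Consider the stellar subdivision of the fan at a nonzero lattice vector $x=\sum_ic_iw_i$ with $c_i\ge0$, and mark $x$. Every maximal cone containing $x$ is replaced by the cones in which $x$ takes the place of one $w_i$ with $c_i>0$. This multiplies $\delta$ by $c_i$, and it multiplies $H$ by at most $1+\max_jc_j$. If only one $c_i$ is nonzero, the operation just changes a marking.

*Odd primes.* Suppose an odd prime $p$ divides some $\delta(\sigma)$. Then there is a lattice vector $\frac1p\sum_iz_iw_i$ with integers $0\le z_i<p$, not all zero. For each $z_i>p/2$, write $p-z_i=2^ab$ with $b$ odd, and replace $z_i$ by $2^a(p-b)$. This does not change $z_i$ modulo $p$.

Since $p-b$ is even and $2^a<p/2$, every nonzero $z_i$ now has odd part less than $p/2$ and satisfies $z_i/p<p/2$. Subdivide at $x=\frac1p\sum_iz_iw_i$. In every affected cone, the odd part of $\delta$ is at least halved.

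Odd parts therefore never exceed $V$, so $p\le V$ throughout, and each cone descends from an initial cone through at most $\ell$ such steps. Each step multiplies $\delta$ by at most $V/2$ and $H$ by at most $V$. The process ends with a fan in which every $\delta$ is a power of two and
$$\delta\le V(V/2)^\ell=2^{\ell^2},\qquad H\le dM\,2^{\ell^2}.$$

*The prime two.* While some $\delta(\sigma)>1$, subdivide at a nonzero lattice vector $\frac12\sum_iz_iw_i$ with $z_i\in\{0,1\}$. This halves $\delta$ and multiplies $H$ by at most $3/2$ in every affected cone. Each cone descends through at most $\ell^2$ such steps.

The final fan is unimodular, and all its generators satisfy
$$h\le c_d:=dM\,3^{\ell^2}.$$
Since $\log_2M$ and $\ell$ are at most $d^{O(d)}$, we have $c_d\le2^{d^{O(d)}}$. ∎

## 6. Proof of Theorem B

We use the Knudsen–Mumford–Waterman theorem in its original form, for complexes with an integral structure.

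**Theorem** [KKMS, Chapter III]. *Let $U$ be a finite simplicial complex, not necessarily embedded in a vector space. Suppose each simplex has the structure of a lattice simplex, compatibly with passing to faces. Then, for some positive integer $\nu$, the dilated complex $\nu U$ has a subdivision into unimodular lattice simplices.*

Let $P$ be a lattice $n$-polytope. Take the barycentric subdivision of the triangulation from Theorem C, and dilate it by $c=(n+1)!\,M_n!$. This gives a lattice triangulation $T$ of $cP$ whose simplices have normalized volume at most $V'=n!\,(cM_n)^n$. Color each vertex by the dimension of the face of which it is the barycenter. The vertices of each simplex then have distinct colors in $\{0,\dots,n\}$.

Define the *type* of a simplex with color set $I$ and vertices $(v_i)_{i\in I}$ to be $(I,L)$, where
$$L=\Big\{a\in\mathbb R^I:\sum_{i\in I}a_i(v_i,1)\in\mathbb Z^{n+1}\Big\}.$$
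The type determines the colored simplex up to lattice isomorphism. Its face with color set $J$ has type $(J,L\cap\mathbb R^J)$. The lattice $L$ contains $\mathbb Z^I$ with index at most $V'$. So only finitely many types occur as $P$ ranges over all lattice $n$-polytopes.

Take one lattice simplex of each type that occurs, and identify each of its faces with the simplex of the corresponding type. This gives a finite cell complex $U_n$ that depends only on $n$. Two of its simplices may meet in several faces. However, after barycentric subdivision and dilation by $(n+1)!$, it satisfies the hypotheses of the theorem above. Hence $\nu U_n$ has a unimodular subdivision for some $\nu$ depending only on $n$.

The natural map $T\to U_n$ is a lattice isomorphism on each simplex and is compatible with faces. Pulling back the subdivision gives a unimodular triangulation of $\nu cP$. So we may take $\nu_n=\nu c$. ∎

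## 7. What remains open

Some dependence on $d$ in Theorem A is necessary. Take the positive orthant with the lattice $\mathbb Z^d+\mathbb Z\cdot\frac12(1,\dots,1)$. Every lattice basis in the orthant contains a vector with all coordinates at least $\frac12$, so $c_d\ge d/2$. Our upper bound is far larger, and the bounds of [BvT, vT] remain numerically better when $\mu$ is small relative to $d$. I do not know whether $c_d$ can be polynomial in $d$.

The pinwheel pieces do not meet face to face, and the triangulations constructed here are not claimed to be regular. Also, Theorem B gives one factor $\nu_n$ for all $n$-polytopes. It does not give a threshold, depending only on $n$, beyond which every factor works.
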